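\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
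\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}

\title[Spectral gaps via kinetic Brownian motion]{The Pollicott--Ruelle spectral gap via kinetic Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact negatively curved manifold, Drouot proved that the eigenvalues of the generator of the kinetic Brownian motion converge on bounded sets to the Pollicott--Ruelle resonances as the noise vanishes. We prove convergence in a whole half-plane. This gives a spectral gap that is uniform in the noise and answers a question of Tao--Zworski. For almost every metric we identify the largest such half-plane in terms of a topological pressure. We deduce Drouot's conjecture on the limit of the spectral gap for almost every metric, and for all locally symmetric ones.
\end{abstract}

\maketitle

\section{Introduction}

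Let $\Mm$ be a smooth compact connected Riemannian manifold of dimension $d\geq2$ and of negative curvature. Let $H_1$ be the geodesic vector field on $S^*\Mm$ and $\Delta_\Ss\geq0$ the Laplacian of the fibers. The kinetic Brownian motion is governed by
\[ P_\epsi=\tfrac1i(H_1+\epsi\Delta_\Ss). \]
Drouot \cite{Dr} showed that the $L^2$-spectrum $\Sigma(P_\epsi)$ converges on bounded sets, as $\epsi\to0^+$, to the set $\Res(P_0)$ of Pollicott--Ruelle resonances. This leaves room for eigenvalues that escape to infinity along the real axis. It therefore gives no lower bound on the first of the two gaps
\[ \nu_\epsi=\inf\{-\Im\lambda:\lambda\in\Sigma(P_\epsi)\setminus0\},\qquad \nu_0=\inf\{-\Im\lambda:\lambda\in\Res(P_0)\setminus0\}. \]
The number $\nu_\epsi$ is the optimal rate of convergence to equilibrium, and Drouot conjectured that $\nu_\epsi\to\nu_0$.

\begin{theorem}\label{thm:1}
For every negatively curved metric, $\liminf_{\epsi\to0^+}\nu_\epsi>0$. For almost every negatively curved metric, and for every locally symmetric one, $\lim_{\epsi\to0^+}\nu_\epsi=\nu_0$.
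\end{theorem}

``Almost every'' refers to the random conformal perturbations of \S\ref{sec:random}, which can be taken arbitrarily $C^\infty$-close to any given negatively curved metric. In particular the conjecture holds on a $C^\infty$-dense set of metrics.

Theorem \ref{thm:1} follows from two finer results. Let $\psi$ be the infinitesimal unstable Jacobian and $\Pr$ the topological pressure, and set
\[ \beta_0=\frac12\min_m\int\psi\,dm,\qquad \beta_1=-\frac12\Pr(-2\psi), \]
where $m$ ranges over flow-invariant probability measures. Then $0<\beta_0\leq\beta_1$.

\begin{theorem}\label{thm:2}
Let $0<\beta<\beta_0$ and assume that no resonance has imaginary part $-\beta$. There are $\epsi_0,C,s>0$ such that the following holds for $0<\epsi\leq\epsi_0$.
\begin{enumerate}
\item[$(i)$] Counted with multiplicity, $\Sigma(P_\epsi)$ and $\Res(P_0)$ have the same finite number of points in $\{\Im\lambda\geq-\beta\}$, and the former converge to the latter as $\epsi\to0^+$.
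\item[$(ii)$] If $\Pi_\epsi$ is the spectral projection on these eigenvalues, then for $t\geq2$
\[ \|e^{-itP_\epsi}(1-\Pi_\epsi)\|_{H^s\to H^{-s}}+\epsi^{2s}\|e^{-itP_\epsi}(1-\Pi_\epsi)\|_{L^2\to L^2}\leq Ce^{-\beta t}. \]
\end{enumerate}
For almost every metric the same holds with $\beta_0$ replaced by $\beta_1$.
\end{theorem}

\begin{theorem}\label{thm:3}
For almost every metric and every $\beta>\beta_1$, the half-plane $\{\Im\lambda>-\beta\}$ contains infinitely many resonances. Thus $\beta_1$ is optimal in Theorem \ref{thm:2}.
\end{theorem}

We do not settle the conjecture for all metrics. For an arbitrary one we obtain
\begin{equation}\label{eq:squeeze}
\min(\nu_0,\beta_0)\leq\liminf_{\epsi\to0^+}\nu_\epsi\leq\limsup_{\epsi\to0^+}\nu_\epsi\leq\nu_0.
\end{equation}
What remains open is a null set of metrics, all of which satisfy $\nu_0>\beta_0$.

\subsection*{Motivation and outline of proof}
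Tsujii \cite{Ts} and Nonnenmacher--Zworski \cite{NZ} proved that finitely many resonances satisfy $\Im\lambda>-\beta$ when $\beta<\beta_0$. Dyatlov--Zworski \cite{DZ} showed that this strip survives \emph{elliptic} noise. Tao--Zworski \cite{TZ} deduced optimal enhanced dissipation in that case and asked whether it holds for the kinetic Brownian motion. Theorem \ref{thm:2} gives a positive answer for every negatively curved metric: if $\beta<\min(\nu_0,\beta_0)$ and $\underline u$ is the mean of $u$, then
\[ \|e^{-itP_\epsi}u-\underline u\|_{L^2}\leq C\epsi^{-2s}e^{-\beta t}\|u\|_{L^2},\qquad t\geq0,\quad 0<\epsi\leq\epsi_0. \]
The positivity of $\nu_\epsi$ for fixed $\epsi$ is due to Baudoin--Tardif \cite{BT}, and the limit $\epsi\to\infty$ was settled by Ren--Tao \cite{RT}.

The value $\beta_1$ is the essential gap predicted for generic systems by the diagonal approximation; see Faure--Weich \cite{FW} for partially expanding maps. Moy \cite{Mo} obtained it at bounded frequencies for random covers of surfaces, and notes that $\beta_0<\beta_1$ for surfaces of non-constant curvature. Gossart \cite{Go} studied traces for random roof functions up to an Ehrenfest time, and Naud's appendix to \cite{JZ} bounds the essential gap from above by a larger multiple of $|\Pr(-2\psi)|$. To our knowledge, the almost sure value of the essential gap given by Theorems \ref{thm:2} and \ref{thm:3} is new even without noise.

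We write $e^{-itP_\epsi}$ as an average of composition operators and test them on wave packets. In \S\ref{sec:3} we show that frequencies beyond $\epsi^{-1}$ are damped. In \S\ref{sec:4} a weight reduces the problem to a neighborhood of the trapped set, where Bessel's inequality gives the rate $\beta_0$. The weight combines the cones of Baladi--Tsujii \cite{BaTs} with the scaling of Tsujii \cite{Ts} and Faure--Tsujii \cite{FT}.

In \S\ref{sec:5} we justify the diagonal approximation for random metrics, at frequency $1/h$ and up to any multiple of the time $\log(1/h)$. A conformal bump met by only one of two geodesics decorrelates them. Such bumps are also used by Drach--Kaloshin \cite{DK} to separate lengths. At our times they cannot separate all pairs, but each geodesic has only $h^{-o(1)}$ inseparable partners. As in Sieber--Richter \cite{SR}, the nontrivial partners come from self-encounters. The theorems are proved in \S\ref{sec:6}.

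\section{Preliminaries}

\subsection{The kinetic Brownian motion as a random flow}\label{sec:flow}
Let $\MM=S^*\Mm$, of dimension $D=2d-1$, with the Sasaki metric. Let $\varphi_t$ be the geodesic flow, $\alpha$ the contact form, $\mu$ the Liouville measure and $\iota$ the antipodal map of the fibers. For $0\leq\epsi\leq1$ we put
\[ L_\epsi=iP_\epsi,\qquad z=i\lambda,\qquad U_t=e^{-tL_\epsi},\qquad \sigma=\sqrt{2\epsi}. \]
Note that $U_t^*=\iota^*U_t\iota^*$. Eigenvalues for $\epsi>0$, and resonances for $\epsi=0$, are the poles of the meromorphic continuation of $(L_\epsi-z)^{-1}:C^\infty\to\mathcal D'$ from $\Re z<0$. The multiplicity is the rank of the residue.

In a local orthonormal frame, $-\Delta_\Ss$ is the sum of the squares of the rotation fields of the fibers. A quadratic partition of unity on $\Mm$ gives $\Delta_\Ss=-\sum X_k^2$, with $X_k$ divergence-free and $\alpha(X_k)=0$. Hence
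\[ U_tu=\mathbb E[u\circ F_t],\qquad dF_t=-H_1(F_t)\,dt+\sigma\sum X_k(F_t)\circ dB^k_t,\qquad F_0=\mathrm{Id}, \]
where the $F_t$ are volume-preserving diffeomorphisms. We use the following fact \cite[Chapter 4]{Ku}, in which parameters are treated as extra variables:
\begin{equation}\label{eq:kunita}
\mathbb E\sup_{u\leq t}\|F_u\|_{C^k}^q\leq C_{k,q,t}.
\end{equation}
The $C^k$ norm is joint in $x$, $\sigma$ and any other parameter in a bounded interval, and the constant depends on finitely many derivatives of the coefficients. In particular $\|U_t\|_{H^s\to H^s}\leq C_se^{C_st}$ for $s\in\mathbb Z$, uniformly in $\epsi$.

\subsection{Dynamical systems}\label{sec:dyn}
We have $\ker\alpha=E_s\oplus E_u$. Let
\[ J_t(x)=|\det d\varphi_t|_{E_u(x)}|=\exp\int_0^t\psi(\varphi_ux)\,du, \]
and write $J_\gamma=\exp\int_\gamma\psi$ for an orbit segment or a closed orbit $\gamma$, of length $|\gamma|$. Fix $c_0>0$ small compared with the injectivity radius. The following facts are standard \cite{FH,PPS}.
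\begin{enumerate}
\item[(D1)] $J_t(x)\geq c_\delta e^{(2\beta_0-\delta)t}$ for every $\delta>0$.
\item[(D2)] Orbit segments that stay $c_0$-close have comparable $J_\gamma$. By the Gibbs property, $\sum_{x\in E}J_t(x)^{-2}\leq C_ce^{-2\beta_1t}$ for every $(t,c)$-separated set $E$.
\item[(D3)] $\beta_0\leq\beta_1<2\beta_0$. The first inequality follows from Ruelle's inequality. The second holds because the unique equilibrium state of $-2\psi$ has positive entropy.
\item[(D4)] For fixed $c>0$ and large $t$, the sum of $J_\gamma^{-2}$ over primitive closed orbits with $||\gamma|-t|\leq c$ is comparable to $t^{-1}e^{-2\beta_1t}$.
\end{enumerate}
We also use Lipschitz shadowing \cite[Theorem 1.5.1]{Pi}: a $\delta$-pseudo-orbit of length $t\geq1$ stays within $Ct\delta$ of an orbit. The factor $t$ accounts for the time change.

\subsection{Random metrics}\label{sec:random}
Fix a negatively curved metric $g_0$. For $j\geq j_0$ let $\{z_{j,i}\}_i$ be a maximal $2^{-j}$-separated subset of $(\Mm,g_0)$. Choose $b_{j,i}\in C^\infty(\Mm,[0,1])$ equal to $1$ on $B(z_{j,i},2\cdot2^{-j})$, supported in $B(z_{j,i},3\cdot2^{-j})$, and with $\|b_{j,i}\|_{C^k}\leq C_k2^{jk}$. Let $\theta_{j,i}$ be independent random variables with a common density in $C_0^\infty((-1,1))$, and set
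\[ g=e^{2f}g_0,\qquad f=\sum_{j\geq j_0}\frac1{j!}\sum_i\theta_{j,i}b_{j,i}. \]
For each $j$ the supports have bounded overlap. So $f$ is smooth, and it tends to $0$ in $C^\infty$ as $j_0\to\infty$, uniformly in $\theta$. We take $j_0$ so large that every sample is negatively curved. A property holds for \emph{almost every metric} if it holds almost surely for every such choice of data.

We write $\bP,\bE$ for probability and expectation in $\theta$. We write $\bE_j$ for integration in the variables $(\theta_{j,i})_i$ of level $j$ only. We identify $\MM$ with the bundle of rays in $T^*\Mm$. Then $\ker\alpha$, $\Delta_\Ss$ and the $X_k$ do not depend on $f$, while $\alpha=e^f\alpha_0$ and $\mu=e^{d\cdot f}\mu_0$.

\subsection{Wave packets}\label{sec:wp}
Decompose $\xi\in T^*\MM$ as $\xi=\omega\alpha+\xi_H$, where $\omega=\xi(H_1)$ and $\xi_H=\xi_s+\xi_u\in E_s^*\oplus E_u^*$. Choose smooth sections $Z_1,\dots,Z_p$ of $\ker\alpha$ with $|\xi_H|^2=\sum\xi(Z_i)^2$, and set
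\[ \zeta=|\xi|^{-1/2}(\xi(Z_i))_i\in\R^p,\qquad\text{so that }|\zeta|\leq|\xi|^{1/2}. \]
A diffeomorphism $F$ acts on $T^*\MM$ by $\tilde F(F(x),\xi)=(x,dF(x)^T\xi)$. For $t>0$, the map $\tilde\varphi_{-t}$ preserves $\omega$, expands $\xi_u$ and contracts $\xi_s$.

Embed $S^*\MM$ in the unit sphere of a Euclidean space, and extend the embedding to a map $\Theta$ on $T^*\MM$ that is homogeneous of degree $\frac12$. Put $\bd(\xi,\xi')=|\Theta(\xi)-\Theta(\xi')|$. By homogeneity $\zeta$ and $\tilde F$ are Lipschitz for $\bd$. The base points satisfy $|\xi|^{1/2}\operatorname{dist}(x,x')\leq C\bd(\xi,\xi')$.

Take finitely many charts onto $B(0,3)\subset\R^D$, in which $\mu=m_a\,dx$. Take real cutoffs $\chi_a$ supported in $B(0,1)$ with $\sum\chi_a^2=1$. Let $\Omega$ be the set of $\rho=(a,y,\eta)$ with $y,\eta\in\R^D$, with Lebesgue measure, and put $r=\lr\eta^{1/2}$. We attach to $\rho$ the covector $\xi=\eta\cdot dx$ at the point $x_\rho$ of $\overline{B(0,2)}$ nearest to $y$. Functions on $T^*\MM$ are evaluated at $\rho$ in this way. With $\vartheta\in C_0^\infty(B(0,\frac12))$ real and $\int\vartheta^2=1$, define
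\[ q_\eta(v)=\lr v^{-D/4}\vartheta\Big(\frac{\eta-v}{\lr v^{1/2}}\Big),\qquad \Phi_\rho(x)=\frac{\chi_a(x)}{m_a(x)^{1/2}}\int e^{i(x-y)\cdot v}q_\eta(v)\frac{dv}{(2\pi)^D}, \]
and $\TT u(\rho)=\lr{u,\Phi_\rho}$. Since $\int q_\eta(v)^2d\eta=1$, Plancherel's theorem gives
\[ \TT^*\TT=1,\qquad \|\lr\eta^s\TT u\|_{L^2(\Omega)}\asymp\|u\|_{H^s}. \]

A \emph{packet family} is a family $\Psi_\rho$, supported in the ball $B(0,2)$ of the chart $a$, with
\[ |\p_x^\kappa(e^{-ix\cdot\eta}\Psi_\rho(x))|\leq C_{\kappa,N}\,r^{D/2+|\kappa|}\lr{r(x-y)}^{-N}\quad\text{for all }\kappa,N. \]
The $\Phi_\rho$ form a packet family. For any vector field $Y$, the operator $r^{-1}(Y-i\xi(Y))$ preserves packet families, because $|x-x_\rho|\leq|x-y|$. The next lemma is a form of the almost diagonalization of C\'ordoba--Fefferman \cite{CF}.

\begin{lem}\label{lem:wp}
Let $\Psi,\Psi'$ be packet families, $F$ a diffeomorphism, $b\in C^\infty(\MM)$, and $K(\rho,\rho')=\lr{b\,\Psi'_{\rho'}\circ F,\Psi_\rho}$. For every $N$, the integral of $\lr{\bd(\rho,\tilde F\rho')}^N|K(\rho,\rho')|$ in either variable is bounded uniformly in the other. The bound is polynomial in finitely many derivatives of $b$, $F$ and $F^{-1}$.
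\end{lem}

\begin{proof}
In charts the phase is $F(x)\cdot\eta'-x\cdot\eta$. Let $r_+=\max(r,r')$ and $v(x)=(dF(x)^T\eta'-\eta)/r_+$. The operator $\lr v^{-2}(1-ir_+^{-1}v\cdot\nabla)$ fixes the exponential, and each derivative of $v$ or of the amplitude costs $O(r_+)$. Integration by parts gives, for every $N$,
\[ |K|\leq C_N(rr')^{D/2}\int Q(x)^{-N}dx,\qquad Q=\lr{r(x-y)}\lr{r'(F(x)-y')}\lr{v(x)}, \]
where we integrate over the support of the amplitude. The triangle inequality through $(x,\eta)$ and $(x,dF(x)^T\eta')$ gives $\lr{\bd(\rho,\tilde F\rho')}\leq CQ(x)$. Also $r/r'+r'/r\leq C\lr v$, so at the cost of a power of $\lr v$ we may replace $r'$ by $r$. The integrals in $y'$, $\eta'$ and $x$ then contribute $r^{-D}$, $r^D$ and $r^{-D}$, which cancel the prefactor $r^D$. The integral in $\rho$ is symmetric.
\end{proof}

By Schur's test, the part of $K$ where $\bd(\rho,\tilde F\rho')\geq M$ has operator norm $O(M^{-N})$. Taking $F=\mathrm{Id}$ shows that $f\mapsto\int f(\rho)\Psi_\rho\,d\rho$ is bounded on $L^2$ for every packet family.

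\section{Hypoelliptic smoothing}\label{sec:3}

\begin{proposition}\label{prop:smooth}
For $N\in\mathbb N$, $t\geq1$ and $0<\epsi\leq1$, we have $\|U_t\|_{L^2\to H^N}\leq C_N\epsi^{-N}$. The same bound holds for $U_t^*$.
\end{proposition}

The proof uses a time-weighted functional in the manner of H\'erau \cite{He}. Related functionals for the flat torus appear in \cite{CDG}.

\begin{proof}
As in \cite[\S2.2]{Dr}, we lift to the orthonormal frame bundle. It carries divergence-free horizontal fields $H_1,\dots,H_d$ and vertical fields $V_{k\ell}$, $k<\ell$, with $[V_{k\ell},H_m]=\delta_{km}H_\ell-\delta_{\ell m}H_k$. The brackets $[H_k,H_\ell]$ are vertical. The operators $\Delta^V=-\sum V_{k\ell}^2$ and $\Delta^H=-\sum H_k^2$ commute with every $V_{k\ell}$, and $L_\epsi$ lifts to $H_1+\epsi\Delta^V$. Write $V_k=V_{1k}$ and $\nabla_V=(V_{k\ell})$.

\textbf{Step 1.} Let $u$ be a smooth solution of $\p_tu=-(H_1+\epsi\Delta^V)u$. Define
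\begin{gather*}
E_0=\|u\|^2,\quad E_1=\epsi\|\nabla_Vu\|^2,\quad E_2=\epsi\Re\sum_{k\geq2}\lr{V_ku,H_ku},\quad E_3=\epsi\sum_{k\geq2}\|H_ku\|^2,\\
E_4=\epsi^2\lr{\Delta^Hu,u},\qquad D_1=\epsi^2\|\Delta^Vu\|^2,\\
D_3=\epsi^2\sum_{k\geq2}\|\nabla_VH_ku\|^2,\qquad D_4=\epsi^3\lr{\Delta^H\Delta^Vu,u}.
\end{gather*}
We have $|E_2|\leq\sqrt{E_1E_3}$ and $[H_m,\Delta^V]=2\sum V_{k\ell}[V_{k\ell},H_m]+(d-1)H_m$. Integration by parts gives $\dot E_0=-2E_1$, $\dot E_1=-2D_1-2E_2$ and
\begin{align*}
\dot E_2&\leq-E_3+C\big(E_1+\sqrt{E_1E_3}+\sqrt{D_1D_3}+\sqrt{D_1E_4}\big),\\
\dot E_3&\leq-2D_3+C\big(E_1+E_3+\sqrt{D_3E_4}\big),\\
\dot E_4&\leq-2D_4+C(E_1+E_4).
\end{align*}
From $H_1=[H_2,V_2]$ we get the Pestov-type identity
\[ \|H_1u\|^2=2\Re\lr{H_1V_2u,H_2u}+\|H_2u\|^2+O(\|\nabla_Vu\|^2). \]
It implies $E_4\leq2\sqrt{D_4E_3}+C(E_1+E_3)$.

\textbf{Step 2.} For $0<t\leq1$ put $e_k=t^{k-1}E_k$ and $d_k=t^kD_k$. Then $e_4\leq2\sqrt{d_4e_3}+C(e_1+e_3)$, and Young's inequality gives, for any $\delta>0$,
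\begin{align*}
\p_t(t^3E_3+t^4E_4)&\leq-d_3-e_4+C_1(e_1+e_3),\\
\p_t(t^2E_2)&\leq-\tfrac12e_3+\delta(d_3+e_4)+C_\delta(e_1+d_1),\\
\p_t(tE_1)&\leq-2d_1+e_1+2\sqrt{e_1e_3}.
\end{align*}
Take $a_2=2C_1+2$ and $\delta=1/a_2$, then $a_1\geq a_2^2$ large, then $a_0$ large. The functional
\[ \mathcal E_t(u)=a_0E_0+a_1tE_1+a_2t^2E_2+t^3E_3+t^4E_4 \]
is then nonincreasing, and comparable to $E_0+tE_1+t^3E_3+t^4E_4$.

\textbf{Step 3.} Let $\Lambda=(1+\epsi^2\Delta^V+\epsi^2\Delta^H)^{1/2}$, which commutes with $\Delta^V$. The function $v=\Lambda^su$ solves the same equation with the extra term $Bv$, where $B=[H_1,\Lambda^s]\Lambda^{-s}$. This is an $\epsi$-semiclassical operator of order $0$. So $\|YBv\|\leq C(\|Yv\|+\|v\|)$ for every vector field $Y$, and $\mathcal E_t(Bv)\leq C\mathcal E_t(v)$. Step 2 now gives $\p_t\mathcal E_t(v)\leq C\mathcal E_t(v)$, whence
\[ \|\Lambda^{s+1}u(t)\|\leq C_st^{-2}\|\Lambda^su(0)\|,\qquad 0<t\leq1. \]
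We apply this $N$ times with $t=1/N$, and use that $U_{t-1}$ is an $L^2$-contraction.
\end{proof}

\section{Estimates in anisotropic spaces}\label{sec:4}

We write $\bU_t=\TT U_t\TT^*$, and use bold letters in the same way for other operators. Let $\one_R$ be the indicator of $\{|\zeta|<R\}\subset\Omega$, and $\one_{h,R}$ that of
\[ \Omega_{h,R}=\{|\zeta|<R,\ R^{-1}\leq h|\xi|\leq R\}. \]
The quantity that will control the resolvent is
\[ N_{h,R}^\epsi(t)=\|\one_{h,R}\bU_t\one_{h,R}\|_{L^2\to L^2}\leq1. \]

\subsection{Away from the trapped set}
Set $l=0$ where $|\zeta|<2$. Elsewhere set $l=\pm\lfloor\log_2|\zeta|\rfloor$, with the sign $+$ if and only if $|\xi_s|\geq|\xi_u|$.

\begin{lem}\label{lem:cone}
There are $T_0\geq1$ and $c,M_0>0$ with the following property. If $t\in[T_0,2T_0]$, $l(\rho)\geq l(\rho')$ and $M:=2^{\max(|l(\rho)|,|l(\rho')|)}\geq M_0$, then $\bd(\rho,\tilde\varphi_{-t}\rho')\geq cM$.
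\end{lem}

\begin{proof}
We choose $T_0$ large, then $c$ small and $M_0$ large. Let $\rho''=\tilde\varphi_{-t}\rho'$ and suppose that $\bd(\rho,\rho'')<cM$. We show that $l(\rho)<l(\rho')$.

Since $|\zeta''|\asymp|\zeta'|$ and $\zeta$ is Lipschitz, $|\zeta|$, $|\zeta'|$ and $|\zeta''|$ are all comparable to $M$. So $l(\rho)$ and $l(\rho')$ are nonzero, and $\frac12\leq|\zeta|/|\zeta''|\leq2$. Because $|\zeta|\leq|\xi|^{1/2}$, the base points of $\rho$ and $\rho''$ are $O(c)$-close, and so are the directions of $\xi_H$ and $\xi_H''$. Note that $\omega''=\omega'$. At fixed $\omega$, multiplying $|\xi_H|$ by at least $64$ multiplies $|\zeta|$ by at least $8$.

If $l(\rho)>0$, then $|\xi_s|\geq|\xi_H|/2$, so $|\xi_s''|\geq|\xi_H''|/3$ by continuity of the splitting. Hyperbolicity gives $|\xi_s'|\geq|\xi_u'|$ and $|\xi_H'|\geq64|\xi_H''|$. Thus $|\zeta'|\geq4|\zeta|$ and $l(\rho')>l(\rho)$. If $l(\rho)<0$, we may assume that $l(\rho')<0$. Then $|\xi_H''|\geq64|\xi_H'|$, so $|\zeta|\geq4|\zeta'|$ and again $l(\rho)<l(\rho')$.
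\end{proof}

For $m\in\mathbb N$ put $\|f\|_m=\|2^{ml}f\|_{L^2(\Omega)}$, and use the same symbol for operator norms. Let $\HH$ be the closure of $C^\infty(\MM)$ for the norm $\|\TT u\|_m$. It does not depend on $\epsi$, and $H^m\subset\HH\subset H^{-m}$.

\begin{proposition}\label{prop:escape}
For every $\delta>0$ there are $m$ and $R\geq8$ such that
\[ \|\bU_t-\one_R\bU_t\one_R\|_m\leq\delta,\qquad t\in[T_0,2T_0],\quad 0\leq\epsi\leq1. \]
\end{proposition}

\begin{proof}
Take $R$ to be a power of $2$, and split the operator into blocks according to the values $l,l'$ at the output and the input. Since $\bU_t$ is an $L^2$-contraction, the blocks with $l=l'-k$ together have weighted norm at most $2^{-mk}$. The sum over $k\geq1$ is at most $\delta/2$ if $m$ is large.

In the remaining blocks $l\geq l'$ and $M=2^{\max(|l|,|l'|)}\geq R$. We claim that such a block has $L^2$-norm $O(M^{-\infty})$. For inputs with $|\xi'|>M/\epsi$ this follows from Proposition \ref{prop:smooth} for $U_t^*$. For the other inputs, differentiation in $\sigma$ gives
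\[ \bd(\tilde F_t\rho',\tilde\varphi_{-t}\rho')\leq\mathcal N\sqrt\epsi\,|\xi'|^{1/2}\leq\mathcal NM^{1/2}, \]
where $\mathcal N$ has bounded moments by \eqref{eq:kunita}. Outside an event of probability $O(M^{-\infty})$, Lemma \ref{lem:cone} therefore gives $\bd(\rho,\tilde F_t\rho')\geq cM/2$. Lemma \ref{lem:wp} and \eqref{eq:kunita} prove the claim.

The weights cost at most $M^{2m}$, and $O(\log M)$ blocks share a value of $M$. So the remaining blocks sum to at most $\delta/2$ if $R$ is large.
\end{proof}

In particular $U_t$ is uniformly bounded on $\HH$ for $t\in[T_0,2T_0]$. For $\chi\in C_0^\infty((T_0,2T_0))$ with $\chi\geq0$ and $\int\chi=1$, set
\[ W(z)=\int\chi(t)e^{tz}U_t\,dt. \]

\begin{lem}\label{lem:ell}
Let $\Re z$ be bounded. If $E\subset\{|\zeta|<R\}$ and $r+\epsi r^2\leq\delta|i\omega-z|$ on $E$, then $\bW(z)\one_E$ and $\one_E\bW(z)$ have $L^2$-norm at most $C_R\delta$.
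\end{lem}

\begin{proof}
On $E$ we have $\xi(X_k)=O(Rr)$, because $\alpha(X_k)=0$. Hence
\[ (L_\epsi-z)\Phi_\rho=(i\omega-z)\Phi_\rho+(r+\epsi r^2)\Psi_\rho \]
for a packet family $\Psi$. Dividing by $i\omega-z$ gives $\TT^*\one_E=(L_\epsi-z)A_1+A_2$ with $\|A_1\|+\|A_2\|\leq C_R\delta$. Both $W(z)$ and $W(z)(L_\epsi-z)=\int\chi'(t)e^{tz}U_t\,dt$ are uniformly bounded on $L^2$. This gives the first bound. The second follows in the same way from $L_\epsi^*-\bar z$.
\end{proof}

\subsection{Near the trapped set}

\begin{proposition}\label{prop:trapped}
For every $R$ there is $C_R$ such that, for every $t\geq1$,
\[ \limsup_{(h,\epsi)\to(0,0)}N^\epsi_{h,R}(t)\leq C_R\big(\inf J_t\big)^{-1/2}. \]
\end{proposition}

\begin{proof}
As $\epsi\to0$, $F_t\to\varphi_{-t}$ in probability in every $C^k$. So it suffices to prove the bound for the unitary operator $Au=u\circ F$, uniformly over volume-preserving $F$ in a small $C^k$-neighborhood of $\varphi_{-t}$. This neighborhood and the upper bound on $h$ may depend on $t$. The constants $C$ and $c$ depend on $R$ but not on $t$. Let $u=\TT^*f_1$ and $v=\TT^*f_2$, where $f_1,f_2$ have norm $1$ and are supported in $\Omega_{h,R}$.

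\textbf{Step 1.} For $s$ in the unit ball of $\R^p$, let $G_s=\exp(h^{1/2}\sum s_iZ_i)$ and $\GG_sw=|\det dG_s|^{1/2}w\circ G_s$. This operator is unitary, with inverse $\GG_{-s}$. In a chart,
\[ \eta\cdot(G_s(x)-x)=h^{1/2}\sum s_i\,\eta\cdot Z_i(x)+O(h|\eta|). \]
For $\rho\in\Omega_{h,R}$, all derivatives of this function in $(s,rx)$ are $O(\lr{r(x-y)})$. So $\p_s^\kappa\GG_s\Phi_\rho$ is a packet family, and $\|\p_s^\kappa\GG_su\|\leq C_\kappa$.

Put $v_s=\GG_{-s}A^{-1}v$, so that $\lr{Au,v}=\lr{\GG_{-s}u,v_s}$ for every $s$. Apply Sobolev's inequality to $s'\mapsto\lr{\GG_{-s'}u,v_s}$ and integrate in $s$:
\[ |\lr{Au,v}|^2\leq C\sum_{|\kappa|\leq p}\iint|\lr{\p_{s'}^\kappa\GG_{-s'}u,v_s}|^2ds\,ds'\leq CB. \]
The last step is Bessel's inequality, with $B$ the norm of the operator with kernel $\lr{v_s,v_{s'}}$.

\textbf{Step 2.} Let $K_{s,s'}(\rho,\rho')=\lr{A\GG_{s'}\GG_{-s}A^{-1}\Phi_{\rho'},\Phi_\rho}$. This kernel is Hermitian in the pairs $(s,\rho')$ and $(s',\rho)$. By Schur's test,
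\[ B\leq\sup_{s,\ \rho'\in\Omega_{h,R}}\int\!\!\int_{\Omega_{h,R}}|K_{s,s'}(\rho,\rho')|\,d\rho\,ds'. \]
Up to a Jacobian factor, $A\GG_{s'}\GG_{-s}A^{-1}$ is composition with $G=F^{-1}G_{-s}G_{s'}F$. This map tends to the identity in $C^{k-1}$ as $h\to0$. So Lemma \ref{lem:wp} applies to it with constants independent of $t$.

Let $Z=\sum(s_i'-s_i)Z_i$. Then $G^*\alpha=\alpha+h^{1/2}\mathcal L_{F^*Z}\alpha+O_t(h)$. If $F$ is close enough to $\varphi_{-t}$, the form $\mathcal L_{F^*Z}\alpha$ is within $1$ of $\mathcal L_Y\alpha=d\alpha(Y,\cdot)$, where $Y=\varphi_{-t}^*Z$ is a section of $\ker\alpha$. Now $d\alpha$ is nondegenerate on $\ker\alpha$, and $\xi'=\omega'\alpha+O(h^{-1/2})$ with $|\omega'|\asymp h^{-1}$. Hence $|\zeta(\tilde G\rho')|\geq c|Y(x_{\rho'})|-C$. Since $|\zeta(\rho)|<R$, Lemma \ref{lem:wp} yields
\[ \int_{\Omega_{h,R}}|K_{s,s'}(\rho,\rho')|\,d\rho\leq C\lr{Y(x_{\rho'})}^{-d}. \]
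The linear map $s'-s\mapsto Y(x_{\rho'})$ has the same nonzero singular values as $d\varphi_t|_{\ker\alpha}$ at $\varphi_{-t}(x_{\rho'})$. The product of the largest $d-1$ of them is at least $\inf J_t$. Integrating in $s'$ gives $B\leq C/\inf J_t$.
\end{proof}

\subsection{The resolvent at high frequency}

\begin{proposition}\label{prop:high}
Let $0<\beta<\beta'$. There are $m,R,C,c>0$ with the following property. Let $h,\epsi\leq c$, and assume that for some $k\geq1$
\[ Y:=1+\int_1^{2kT_0}e^{2\beta't}N^\epsi_{h,R}(t)^2dt\quad\text{satisfies}\quad Ce^{-ck}Y^{1/2}\leq\tfrac12. \]
Then $(L_\epsi-z)^{-1}$ has no pole in $\{-1\leq\Re z\leq\beta,\ 1\leq h|\Im z|\leq2\}$, and its norm $H^m\to H^{-m}$ there is $O(Y^{1/2})$.
\end{proposition}

\begin{proof}
Let $c_1=(\beta'-\beta)T_0$. Write $\bW=\bW(z)=\bB+\bC$ with $\bC=\one_{h,R}\bW\one_{h,R}$. On $\{|\zeta|<R\}\setminus\Omega_{h,R}$ we have $|i\omega-z|\geq c(h^{-1}+|\xi|)$ for small $h$. The weight is bounded above and below on $\{|\zeta|<R\}$. So Proposition \ref{prop:escape} and Lemma \ref{lem:ell} give
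\[ \|\bB\|_m\leq\delta e^{2\beta T_0}+C_{m,R}(h^{1/2}+\epsi)\leq e^{-c_1}, \]
provided that first $\delta$, and then $h$ and $\epsi$, are small.

For $1\leq b\leq k$, the convolution power $\chi^{*b}$ is supported in $[bT_0,2bT_0]$ and has $L^2$-norm at most $\|\chi\|_{L^2}$. Therefore
\[ \|\one_{h,R}\bW^b\one_{h,R}\|\leq\int\chi^{*b}(t)e^{\beta t}N^\epsi_{h,R}(t)\,dt\leq Ce^{-c_1b}Y^{1/2}. \]
Expand $\bW^n$ according to the first and last occurrences of $\bC$:
\[ \bW^n=\bB^n+\sum_{a+a'=n-1}\bB^a\bC\bB^{a'}+\sum_{a+b+a'=n-2}\bB^a\bC\bW^b\bC\bB^{a'}. \]
This gives $\|W^n\|_{\HH\to\HH}\leq Ce^{-c_1n/2}Y^{1/2}$ for $n\leq k$. By assumption $\|W^k\|\leq\frac12$, so $\sum_{n\geq0}W^n$ converges on $\HH$ with norm $O(Y^{1/2})$.

Finally $1-W=(L_\epsi-z)Q$, where $Q=\int\chi(t)\int_0^te^{uz}U_u\,du\,dt$ is uniformly bounded on $H^{-m}$. Thus $Q\sum W^n$ is holomorphic in $z$, obeys the required bound, and equals the $L^2$-resolvent when $\Re z<0$.
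\end{proof}

\subsection{The resolvent at bounded frequency}
The convergence in the next statement is Drouot's theorem. We include a proof because we also need the uniform bound.

\begin{proposition}\label{prop:low}
On bounded sets, the poles of $(L_\epsi-z)^{-1}$ converge with multiplicity to those of $(L_0-z)^{-1}$. On a compact set free of the latter, $(L_\epsi-z)^{-1}:H^m\to H^{-m}$ is uniformly bounded, for some $m$ and all small $\epsi$.
\end{proposition}

\begin{proof}
Fix $R_0\geq1$, take $\chi$ supported in $(T_0,T_0+1/R_0)$, and let $\hat\chi(z)=\int\chi(t)e^{-tz}dt$. On $\mathcal S=\{|\Im z|\leq R_0,\ \Re z\leq R_0\}$ we have $|\hat\chi|\geq\frac12e^{-2T_0R_0}=:4\delta$. Write $W_\epsi=W(0)$. Apply Proposition \ref{prop:escape}, and Lemma \ref{lem:ell} to the part of $\{|\zeta|<R\}$ where $|\xi|$ exceeds a large constant. For small $\epsi$ this gives
\[ \|W_\epsi u\|_\HH\leq2\delta\|u\|_\HH+C\|u\|_{H^{-m-2}}. \]
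The inclusion $\HH\subset H^{-m-2}$ is compact, and $W_\epsi$ is uniformly bounded on $H^{-m-2}$. By Duhamel's formula $\|W_\epsi-W_0\|_{\HH\to H^{-m-2}}=O(\epsi)$.

Under these hypotheses the theorem of Keller--Liverani \cite{KL} gives the following. The essential spectral radius of $W_\epsi$ on $\HH$ is at most $2\delta$. Fix a circle centered at $0$, of radius in $(2\delta,3\delta)$, that avoids the spectrum of $W_0$. For small $\epsi$ the resolvents of $W_\epsi$ are uniformly bounded on this circle. The projection $\pi_\epsi$ on the spectrum outside it has constant finite rank, and $\pi_\epsi\to\pi_0$ as operators $\HH\to H^{-m-2}$.

The operator $L_\epsi W_\epsi=\int\chi'(t)U_t\,dt$ is bounded on $\HH$ and commutes with $W_\epsi$. So $L_\epsi$ preserves the range of $\pi_\epsi$; call the restriction $A_\epsi$. If $(e_i)$ is a basis of the range of $\pi_0$, then $\pi_\epsi e_i\to e_i$ and $L_\epsi\pi_\epsi e_i\to L_0e_i$ as distributions. Hence the matrix of $A_\epsi$ in the basis $(\pi_\epsi e_i)$ converges to that of $A_0$.

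With $Q(z)=\int\chi(t)\int_0^te^{(u-t)z}U_u\,du\,dt$ we have $(L_\epsi-z)Q(z)=\hat\chi(z)-W_\epsi$. Therefore
\[ (A_\epsi-z)^{-1}\pi_\epsi+Q(z)(\hat\chi(z)-W_\epsi)^{-1}(1-\pi_\epsi):H^m\to H^{-m} \]
is a right inverse of $L_\epsi-z$ on $\mathcal S$. For very negative $\Re z$ the operator $L_\epsi-z$ is injective on $H^{-m}$, so this formula is the continuation of the resolvent. Its second term is holomorphic, and bounded on compact subsets of $\mathcal S$ uniformly in $\epsi$. Both claims now follow from the convergence of $A_\epsi$.
\end{proof}

\section{Long orbits of random metrics}\label{sec:5}

\subsection{Resampling one scale}
Fix $\KK\geq1$. Let $h$ be small, let $1\leq t\leq\KK\log(1/h)$, and let $j=j(h)$ be the least integer with $1/j!\leq h^{1/4}$. We write $A\lessapprox B$ if $|A|\leq C_\delta h^{-\delta}B$ for every $\delta>0$. Then
\[ j\asymp\frac{\log(1/h)}{\log\log(1/h)},\qquad 2^j\lessapprox1,\qquad t\lessapprox1,\qquad j!\lessapprox h^{-1/4}. \]
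We fix a sample $g$. Unless stated otherwise, orbits, $J_\gamma$ and $\beta_1$ refer to $g$. The average $\bE_j$ runs over \emph{resampled} metrics, which differ from $g$ by $\lessapprox h^{1/4}$ in every $C^k$. Constants may depend on $g$, $\KK$ and $R$, but not on $t$ or on the variables of level $j$.

When we single out an index $i$, we write $b=b_{j,i}$ and $\tau=\theta_{j,i}/j!$. Suppose that $\phi$ is real, $|\phi'|\geq c2^{-j}$, and $\phi^{(k+1)}\lessapprox1$ and $a^{(k)}\lessapprox h^{-C-k/2}$ for all $k\geq0$. Integration by parts gives
\begin{equation}\label{eq:ns}
\text{the mean of }a(\tau)e^{i\phi(\tau)/h}\text{ over }\theta_{j,i}\text{ is }O(h^\infty).
\end{equation}

Let $\Gamma,\Gamma'$ be unions of orbit segments of length at least $1$. We write $\Gamma\sim\Gamma'$ if the projection of each to $(\Mm,g_0)$ lies within $5\cdot2^{-j}$ of that of the other. If $\Gamma\not\sim\Gamma'$, then after possibly exchanging them there is an index $i$ such that
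\begin{equation}\label{eq:sep}
\int_\Gamma b\geq c2^{-j},\qquad \operatorname{dist}(\Gamma',\operatorname{supp}b)\geq2^{-j}.
\end{equation}

\begin{lem}\label{lem:count}
Let $\Gamma$ consist of at most two orbit segments of length at most $t+2$. Let $\hat\Gamma$ be $\Gamma\cup\iota\Gamma$, with each segment prolonged by $1$ at both ends. Consider the orbit segments $\gamma'$ of length in $[1,t+2]$ whose projections lie within $5\cdot2^{-j}$ of that of $\Gamma$.
\begin{enumerate}
\item[$(i)$] Every point of $\gamma'$ is within $Ct2^{-j}$ of $\hat\Gamma$ in $\MM$.
\item[$(ii)$] These segments fall into at most $M_h=\exp(C(\log\log\frac1h)^2)$ classes. Two segments in a class stay $c_0$-close and have $c_0$-close lengths.
\end{enumerate}
\end{lem}

\begin{proof}
Cut the projection of $\Gamma$ into $O(t)$ arcs of length at most $c_1$, where $c_1\ll c_0$. Any subarc of $\gamma'$ of length $c_1$ spends a time at least $c/t$ within $5\cdot2^{-j}$ of one of them. Two short geodesic arcs that are $O(2^{-j})$-close at two places $c/t$ apart make an angle $O(t2^{-j})$. This gives $(i)$.

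For $(ii)$, record the length of $\gamma'$ up to $c_1$. At each time that is a multiple of $\delta j$, record up to $c_1$ the position along $\hat\Gamma$ of a point given by $(i)$. If $\delta$ is small, $\gamma'$ follows the orbit of that point within $o(1)$ for the next $\delta j$ units of time. So segments with the same record stay $c_0$-close. There are at most $(Ct)^{C+Ct/j}\leq M_h$ records.
\end{proof}

Note that $M_h\lessapprox1$, and that $t^CM_he^{-cj}\to0$ for all $C,c>0$. The next lemma will control the dependence of long orbits on parameters.

\begin{lem}\label{lem:ift}
Give $\R^n$, $n\leq Ct$, the sup norm. Let $\FF(\cdot,p)$ map the cube $\{|\mathbf x|\leq h^{1/6}\}$ to $\R^n$, where $p$ is a parameter of fixed dimension. Assume that all derivatives of $\FF$ are $\lessapprox1$, and that
\[ \FF(0,p)\lessapprox h^{1/5},\qquad \p_{\mathbf x}\FF-\AAA\lessapprox h^{1/6},\qquad \|\AAA^{-1}\|\lessapprox1 \]
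for a matrix $\AAA$. Then $\FF(\cdot,p)$ has a unique zero $\mathbf x(p)$, and $\mathbf x(p)\lessapprox h^{1/5}$. The ratio $\det\p_{\mathbf x}\FF(\mathbf x(p),p)/\det\AAA$ is $1+o(1)$. All derivatives of this ratio and of $\mathbf x(p)$ are $\lessapprox1$.
\end{lem}

\begin{proof}
The map $\mathbf x\mapsto\mathbf x-\AAA^{-1}\FF(\mathbf x,p)$ is a contraction of the cube, and $n\|\AAA^{-1}\p_{\mathbf x}\FF-1\|\to0$. For the derivatives, differentiate the equation and use $\p\log\det B=\operatorname{tr}(B^{-1}\p B)$.
\end{proof}

\subsection{Upper bound for the propagator}
From now on we define $\Omega_{h,R}$ using $g_0$, so that it is not random. Since $\ker\alpha$ does not depend on the sample, this only affects the value of $R$.

\begin{proposition}\label{prop:upper}
We have $\ \bE_j\sup_{0\leq\epsi\leq1}N^\epsi_{h,R}(t)^2\lessapprox h^{-3D-2}e^{-2\beta_1t}$.
\end{proposition}

\begin{proof}
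Since $e^{Ct}$ is at most a power of $1/h$, errors $O(h^\infty)$ are harmless, even when $e^{Ct}$ of them are summed. If $\sigma\geq h^{1/3}$, Proposition \ref{prop:smooth} gives $N^\epsi_{h,R}(t)=O(h^\infty)$. For $\sigma\leq h^{1/3}$ we use the Hilbert--Schmidt norm and Sobolev's inequality in $\sigma$. Packets with $|y|\geq3$ contribute $O(h^\infty)$, and the rest of $\Omega_{h,R}$ has volume $O(h^{-D})$. So it suffices to show that, for $\rho,\rho'\in\Omega_{h,R}$ and $n\in\{0,1\}$,
\begin{equation}\label{eq:goal}
\bE_j|S|^2\lessapprox h^{-D-2}e^{-2\beta_1t},\qquad S=\p_\sigma^n\,\mathbb E\lr{\Phi_{\rho'}\circ F_t,\Phi_\rho}.
\end{equation}
Up to $O(h^\infty)$, we may cut the two packets off smoothly at distance $h^{1/4}$ from $x_\rho$ and $x_{\rho'}$.

\textbf{Step 1: the good event.} Let $k=\lfloor t\rfloor$ and write $F_t=f_k\circ\dots\circ f_1$, with equal time steps. Single out an index $i$ and freeze the other variables of level $j$. After rescaling $\tau$ by a power of $2^j$, the coefficients of the equation for $F_t$ are bounded in any given $C^N$.

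We apply \eqref{eq:kunita} and Markov's inequality, letting $N\to\infty$ slowly as $h\to0$. This gives an event of probability $1-O(h^\infty)$ on which all derivatives in $(x,\tau,\sigma)$ of the $f_l$, and of the flows at intermediate times, are $\lessapprox1$. On this event these maps are $C^1$-close to the flow of $-H_1$, with error $\lessapprox h^{1/4}$. The complementary event contributes $O(h^\infty)$ to all quantities below, because $\mathbb E\|F_t\|_{C^1}^2\leq e^{Ct}$.

Let $H_1^\tau$ and $\alpha^\tau$ belong to the resampled metric. From $\alpha^\tau(H_1^\tau)=1$ and $\p_\tau\alpha^\tau=b\alpha^\tau$ we get $\alpha^\tau(\p_\tau H_1^\tau)=-b$. The flow of $H_1^\tau$ preserves $\alpha^\tau$. Comparing with $\sigma=0$, we find on the good event
\begin{equation}\label{eq:delay}
f_l^*\alpha-\alpha\lessapprox h^{1/4},\qquad \alpha(\p_\tau f_l(x))-\int_0^{t/k}b(\varphi_{-u}x)\,du\lessapprox h^{1/4}.
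\end{equation}

\textbf{Step 2: decomposition.} Pass to the universal cover of $\Mm$ and fix a lift of $x_\rho$. Then $S$ is a sum over the lifts of $x_{\rho'}$. Call a lift \emph{active} if some segment $\gamma=\{\varphi_{-u}x:0\leq u\leq t\}$ starts within $h^{1/5}$ of $x_\rho$ and ends within $h^{1/5}$ of that lift. Choose one such $\gamma$, and call the corresponding term $S_\gamma$.

On the good event, shadowing shows that only active lifts contribute. By convexity of the distance between geodesics, the trajectories that contribute to $S_\gamma$ stay within $Ch^{1/5}$ of $\gamma$. Distinct active segments do not stay $c_0$-close in $\MM$. So (D2) and Lemma \ref{lem:count} give
\begin{equation}\label{eq:sum}
\sum_\gamma J_\gamma^{-2}\leq Ce^{-2\beta_1t},\qquad \#\{\gamma':\gamma'\sim\gamma\}\leq M_h.
\end{equation}

\textbf{Step 3: the size of $S_\gamma$.} Use exponential charts at the $k+1$ subdivision points of $\gamma$. Split the coordinates as $(x^s,x^c)$ along $E_s$ and $E_u\oplus\R H_1$. For $|p|\leq Ch^{1/5}$, let
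\[ \FF(x_0,\dots,x_k)=\big(x_0^c-p^c,\ x_1-f_1(x_0),\ \dots,\ x_k-f_k(x_{k-1}),\ x_k^s-p^s\big). \]
Let $\AAA$ be its differential at $0$ when each $f_l$ is replaced by $\varphi_{-t/k}$. Solving for $x^c$ from $0$ to $k$, and for $x^s$ from $k$ to $0$, gives $\|\AAA^{-1}\|\leq Ct$. Eliminating $x_1,\dots,x_k$ shows that $|\det\p_{\mathbf x}\FF|$ is the Jacobian of the map $x_0\mapsto(x_0^c,F_t(x_0)^s)$. In particular $|\det\AAA|\asymp|\det d\varphi_{-t}|_{E_s}|\asymp J_\gamma$.

Lemma \ref{lem:ift} applies with the parameters $(p,\tau,\sigma)$, and we take $p$ as the integration variable. Up to $O(h^\infty)$, $S_\gamma$ is the expectation over the good event of
\begin{equation}\label{eq:osc}
J_\gamma^{-1}\,\p_\sigma^n\int_{|p|\leq Ch^{1/5}}\Phi_{\rho'}(x_k)\,\overline{\Phi_\rho(x_0)}\,a\,dp.
\end{equation}
Here $x_0$, $x_k$ and $a$ are functions of $(p,\tau,\sigma)$, which are $\lessapprox1$ with all their derivatives. Hence
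\begin{equation}\label{eq:size}
S_\gamma\lessapprox h^{-D/2-1}J_\gamma^{-1}.
\end{equation}

\textbf{Step 4: orthogonality.} Let $\gamma\not\sim\gamma'$ and choose $i$ as in \eqref{eq:sep}. On the good event, the trajectories near $\gamma'$ avoid $\operatorname{supp}b$. So $S_{\gamma'}$ is independent of $\tau$ up to $O(h^\infty)$.

For $\gamma$, the integrand of \eqref{eq:osc} has the form \eqref{eq:ns}, with $\phi=h(\eta'\cdot x_k-\eta\cdot x_0)$ in the charts of \S\ref{sec:wp}. Since $x_0^c$ is fixed and $E_s\subset\ker\alpha$, we have $\alpha(\p_\tau x_0)\lessapprox h^{1/6}$. We insert \eqref{eq:delay} in $\p_\tau x_l=df_l\,\p_\tau x_{l-1}+\p_\tau f_l$ and sum over $l$. This gives $\alpha(\p_\tau x_k)-\int_\gamma b\lessapprox h^{1/6}$. The covectors $h\eta$ at $x_0$ and $h\eta'$ at $x_k$ equal $h\omega\alpha$ and $h\omega'\alpha$ up to $O(h^{1/6})$. Therefore
\[ \p_\tau\phi-h\omega'\int_\gamma b\lessapprox h^{1/6},\qquad\text{so}\qquad|\p_\tau\phi|\geq c2^{-j}. \]
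By \eqref{eq:ns}, the mean of $S_\gamma$ over $\theta_{j,i}$ is $O(h^\infty)$. Thus $\bE_jS_\gamma\overline{S_{\gamma'}}=O(h^\infty)$.

For the pairs $\gamma\sim\gamma'$ we use $2|S_\gamma S_{\gamma'}|\leq|S_\gamma|^2+|S_{\gamma'}|^2$. Then \eqref{eq:sum} and \eqref{eq:size} give \eqref{eq:goal}.
\end{proof}

\subsection{Lower bound for the trace}
Now let $t=\KK\log(1/h)$. Fix $\chi_0\in C_0^\infty((-2,2),[0,1])$ equal to $1$ near $[-1,1]$, and set
\[ \mathcal Z_h=\sum_\gamma\frac{|\gamma|^\#}{|\det(1-\mathcal P_\gamma)|}\,\chi_0(|\gamma|-t)\,e^{i|\gamma|/h}. \]
The sum is over closed orbits, $|\gamma|^\#$ is the primitive period, and $\mathcal P_\gamma$ is the linearized Poincar\'e map. We match the closed orbits of different metrics by their free homotopy classes in $\Mm$. Under resampling, only those whose $g$-length lies in $[t-2,t+2]$ contribute.

Let $\Gamma$ be a $q$-tuple of such orbits, with $q\in\{1,2\}$, and let $J_\Gamma$ be the product of their Jacobians. Parametrize $\Gamma\cup\iota\Gamma$ by $2q$ disjoint circles. We call $\Gamma$ \emph{simple} if any two points of these circles with $2^{-j/2}$-close images lie on the same circle, at distance at most $c_0$ along it. The orbits of a simple tuple are primitive.

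\begin{lem}\label{lem:simple}
If $\Gamma$ is simple and $\Gamma'\sim\Gamma$, then each orbit of $\Gamma'$ belongs to $\Gamma$ or to $\iota\Gamma$. Moreover,
\[ \sum_{\Gamma\text{ not simple}}J_\Gamma^{-2}\leq Ct\,e^{-cj}e^{-2q\beta_1t}. \]
\end{lem}

\begin{proof}
By Lemma \ref{lem:count}, each point of an orbit $\gamma'$ of $\Gamma'$ is $Ct2^{-j}$-close to a point of the circles. This closeness persists for a unit of time under the flow. By simplicity, $\gamma'$ follows a single circle at all times. So it is freely homotopic to a multiple of that circle, and comparing lengths proves the first claim.

Let $\ell=\delta j$ with $\delta$ small. We claim that a non-simple $\Gamma$ contains disjoint parameter arcs $I,I'$ of length $\ell$ such that $I'$ stays within $2^{-j/4}$ of $I$ or of $\iota I$. Take two points that violate simplicity. Their orbits stay $2^{-j/3}$-close for times $|u|\leq4\ell$. The arcs centered at these points work, unless both come from the same $\gamma$ at a parameter distance $|u|<\ell$. There are two such cases.

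If the points are $\gamma(0)$ and $\iota\gamma(u)$, then $\gamma(u/2)$ is close to $\iota\gamma(u/2)$, which is impossible. If they are $\gamma(0)$ and $\gamma(u)$, with $c_0<u<\ell$, we replace $u$ by a multiple of it in $(\ell,2\ell]$. This multiplies distances by at most $2\ell/c_0$, and proves the claim.

Now record the following data, with a fixed precision much smaller than $c_0$. First record the lengths, the position of $I$ and its orientation, taking $I'$ to be the final arc of its orbit. This leaves $O(t)$ choices. Then, for each component of $\Gamma\setminus I'$, record a point of a fixed maximal separated set whose orbit shadows it. The record determines $I$, hence $I'$, hence the homotopy classes, hence $\Gamma$. By (D1) and (D2), the sum in the lemma is at most
\[ C_{\delta'}\,t\,e^{-2\beta_1(qt-\ell)}\,e^{-(4\beta_0-\delta')\ell} \]
for every $\delta'>0$. We conclude with $\beta_1<2\beta_0$.
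\end{proof}

\begin{proposition}\label{prop:lower}
For small $h$, $\ \bE_j|\mathcal Z_h|^2\geq c\,te^{-2\beta_1t}$ and $\bE_j|\mathcal Z_h|^4\leq C(te^{-2\beta_1t})^2$.
\end{proposition}

\begin{proof}
Place $k=\lfloor t\rfloor$ equally spaced sections along $\gamma$, tangent to $\ker\alpha$. Let $f_l$ be the Poincar\'e maps between them for a resampled metric. We apply Lemma \ref{lem:ift} to $\FF=(x_l-f_l(x_{l-1}))_{l\in\mathbb Z/k}$, with parameter $\tau$ and with $\AAA$ the differential for $g$. Here $\|\AAA^{-1}\|\leq C$ by hyperbolicity, and $|\det\AAA|\asymp J_\gamma$.

The zero of $\FF$ is the resampled closed orbit, and $|\det\p_{\mathbf x}\FF|=|\det(1-\mathcal P_\gamma)|$ there. So all $\tau$-derivatives of the resampled length, and of $J_\gamma/|\det(1-\mathcal P_\gamma)|$, are $\lessapprox1$. By the first variation formula, $\p_\tau|\gamma|$ is the integral of $b$ over the resampled orbit, which is $O(h^{1/6})$-close to $\gamma$.

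Write $\mathcal Z_h^q=\sum_\Gamma e_\Gamma$, so that $|e_\Gamma|\leq Ct^qJ_\Gamma^{-1}$. By \eqref{eq:ns} and \eqref{eq:sep}, $\bE_je_\Gamma\overline{e_{\Gamma'}}=O(h^\infty)$ unless $\Gamma\sim\Gamma'$. A simple tuple has at most $16$ partners, and any tuple has at most $M_h^2$. For $q=2$, (D4) and Lemma \ref{lem:simple} give
\[ \bE_j|\mathcal Z_h|^4\leq Ct^4\big(t^{-2}+M_h^2te^{-cj}\big)e^{-4\beta_1t}\leq Ct^2e^{-4\beta_1t}. \]

For $q=1$, the partners of a simple $\gamma$ are $\gamma$ and $\iota\gamma$, and $e_{\iota\gamma}=e_\gamma$. These pairs contribute nonnegative terms, which are at least $ct^2J_\gamma^{-2}$ when $||\gamma|-t|\leq1$. By (D4) and Lemma \ref{lem:simple}, their sum is at least $cte^{-2\beta_1t}$. In all other pairs both orbits are non-simple. They contribute $O(t^3M_he^{-cj}e^{-2\beta_1t})$, which is negligible.
\end{proof}

\section{Stochastic stability of the spectral gap}\label{sec:6}

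In this section $h$ runs through the negative powers of $2$.

\subsection{Proof of Theorem \ref{thm:2}}
We first show that there are $m,K,R_0,\epsi_0$ such that, for $0\leq\epsi\leq\epsi_0$, the resolvent is holomorphic in the region below and satisfies
\begin{equation}\label{eq:res}
\|(L_\epsi-z)^{-1}\|_{H^m\to H^{-m}}\leq C\lr z^K,\qquad -1\leq\Re z\leq\beta,\quad|\Im z|\geq R_0.
\end{equation}

Let $g$ be arbitrary and $\beta<\beta'<\beta_0$. By Proposition \ref{prop:trapped}, (D1) and Fatou's lemma, the quantity $Y$ of Proposition \ref{prop:high} satisfies $\limsup_{(h,\epsi)\to(0,0)}Y\leq C$, with $C$ independent of $k$. We fix $k$ large and obtain \eqref{eq:res} with $K=0$.

Now let $g$ be random. For rational $\beta'>0$ and integers $R,\KK$, set
\[ Y_h=\int_1^{\KK\log(1/h)}e^{2\beta't}\sup_\epsi N^\epsi_{h,R}(t)^2dt. \]
The conditional Markov inequality gives $\bP(Y_h>h^{-1}\bE_jY_h)\leq h$. By Borel--Cantelli, almost surely, for all $\beta',R,\KK$, we have $Y_h\leq h^{-1}\bE_jY_h$ when $h$ is small. For such a sample and $\beta<\beta'<\beta_1$, Proposition \ref{prop:upper} gives $Y_h\leq h^{-3D-4}$ for small $h$. This exponent does not depend on $\KK$. We can therefore apply Proposition \ref{prop:high} with $k$ a large multiple of $\log(1/h)$, and \eqref{eq:res} follows.

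Part $(i)$ follows from \eqref{eq:res} and Proposition \ref{prop:low}. That proposition also extends the bound \eqref{eq:res} to the whole line $\Re z=\beta$. For $u\in C^\infty$, $t\geq0$ and an integer $N\geq K+2$,
\[ U_tu=\frac1{2\pi i}\int_{\Re z=-1}e^{-tz}(z+2)^{-N}(L_\epsi-z)^{-1}(L_\epsi+2)^Nu\,dz. \]
We move the contour to $\Re z=\beta$. The residues sum to $U_t\Pi_\epsi u$. With $s=m+2N$ we get $\|U_t(1-\Pi_\epsi)\|_{H^s\to H^{-s}}\leq Ce^{-\beta t}$. Finally $U_t(1-\Pi_\epsi)=U_1U_{t-2}(1-\Pi_\epsi)U_1$, and Proposition \ref{prop:smooth} gives the $L^2$ bound. \qed

\subsection{Proof of Theorem \ref{thm:3}}
We use the local trace formula of Jin--Zworski \cite[Theorem 1]{JZ}, whose proof was completed in \cite{JT}. For every $A>0$, as distributions in $u>0$,
\[ \sum_\gamma\frac{|\gamma|^\#\delta(u-|\gamma|)}{|\det(1-\mathcal P_\gamma)|}=\sum_{\lambda\in\Res(P_0),\ \Im\lambda>-A}e^{-i\lambda u}+\mathcal R_A(u). \]
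Here $\mathcal R_A$ is tempered and supported in $[0,\infty)$. Its Fourier transform is holomorphic and polynomially bounded in $\{\Im\lambda\leq A'\}$ for every $A'<A$.

Suppose that the sum over resonances is finite for some $A>\beta_1$. Testing against $\chi_0(u-t)e^{iu/h}$ gives $|\mathcal Z_h|\leq Ch^{-K}e^{-A't}+O(h^\infty)$, with $K$ independent of $\KK$. So for some rational $\beta$ and some integer $\KK$, the sample belongs to the event
\[ E=\{\beta_1<\beta,\ \text{and }|\mathcal Z_h|\leq e^{-\beta t}\text{ for all small }h\}. \]
It remains to show that $\bP(E)=0$.

Let $B_h=\{|\mathcal Z_h|>e^{-\beta t}\}$, so that $\bP(E\cap B_h)\to0$. We have $\bE_j\one_E\to\one_E$ in $L^1$, because $\bE_j$ is a contraction that fixes the functions of the levels below $j$. Hence
\[ \bE[\one_E\,\bE_j\one_{B_h}]=\bE[\one_{B_h}\bE_j\one_E]\to0. \]
On the other hand, Proposition \ref{prop:lower} and the Paley--Zygmund inequality give $\liminf_{h\to0}\bE_j\one_{B_h}>0$ at every point of $E$. By Fatou's lemma, $\bP(E)=0$. \qed

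\subsection{Proof of Theorem \ref{thm:1}}
By exponential mixing \cite{Li}, $0$ is a simple resonance and $\nu_0>0$. Also $0$ is an eigenvalue of every $P_\epsi$. Theorem \ref{thm:2}$(i)$ then gives the lower bound in \eqref{eq:squeeze}, and Proposition \ref{prop:low} gives the upper bound. In particular $\liminf\nu_\epsi>0$.

For almost every metric, \eqref{eq:squeeze} holds with $\beta_1$ in place of $\beta_0$, and Theorem \ref{thm:3} gives $\nu_0\leq\beta_1$. For a locally symmetric metric, $\psi$ is the constant $2\beta_0$. Every large eigenvalue of the Laplacian then yields a resonance on the line $\Im\lambda=-\beta_0$ \cite{DFG,GHW}, so $\nu_0\leq\beta_0$. In both cases $\nu_\epsi\to\nu_0$. \qed

\begin{thebibliography}{DyZw15}
\bibitem[BaTs07]{BaTs} V. Baladi and M. Tsujii, \textit{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms.} Ann. Inst. Fourier 57(2007), 127--154.
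\bibitem[BaTa16]{BT} F. Baudoin and C. Tardif, \textit{Hypocoercive estimates on foliations and velocity spherical Brownian motion.} arXiv:1604.06813.
\bibitem[CoFe78]{CF} A. C\'ordoba and C. Fefferman, \textit{Wave packets and Fourier integral operators.} Comm. Partial Differential Equations 3(1978), 979--1005.
\bibitem[CDG23]{CDG} M. Coti Zelati, H. Dietert and D. G\'erard-Varet, \textit{Orientation mixing in active suspensions.} Ann. PDE 9(2023).
\bibitem[DrKa26]{DK} K. Drach and V. Kaloshin, \textit{Prevalence of sparsity for negatively curved metrics.} arXiv:2610.12351.
\bibitem[Dr16]{Dr} A. Drouot, \textit{Pollicott--Ruelle resonances via kinetic Brownian motion.} arXiv:1607.03841.
\bibitem[DFG15]{DFG} S. Dyatlov, F. Faure and C. Guillarmou, \textit{Power spectrum of the geodesic flow on hyperbolic manifolds.} Anal. PDE 8(2015), 923--1000.
\bibitem[DyZw15]{DZ} S. Dyatlov and M. Zworski, \textit{Stochastic stability of Pollicott--Ruelle resonances.} Nonlinearity 28(2015), 3511--3533.
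\bibitem[FaTs21]{FT} F. Faure and M. Tsujii, \textit{Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum.} arXiv:2102.11196.
\bibitem[FaWe15]{FW} F. Faure and T. Weich, \textit{Asymptotic spectral gap for open partially expanding maps.} arXiv:1504.06728.
\bibitem[FiHa19]{FH} T. Fisher and B. Hasselblatt, \textit{Hyperbolic flows.} European Mathematical Society, 2019.
\bibitem[Go19]{Go} L. Gossart, \textit{Flat trace statistics of the transfer operator of a random partially expanding map.} arXiv:1902.00270.
\bibitem[GHW21]{GHW} C. Guillarmou, J. Hilgert and T. Weich, \textit{High frequency limits for invariant Ruelle densities.} Ann. H. Lebesgue 4(2021), 81--119.
\bibitem[H\'e07]{He} F. H\'erau, \textit{Short and long time behavior of the Fokker--Planck equation in a confining potential and applications.} J. Funct. Anal. 244(2007), 95--118.
\bibitem[JiTa22]{JT} L. Jin and Z. Tao, \textit{Flat trace estimates for Anosov flows.} arXiv:2204.02677.
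\bibitem[JiZw17]{JZ} L. Jin and M. Zworski, \textit{A local trace formula for Anosov flows,} with appendices by F. Naud. Ann. Henri Poincar\'e 18(2017), 1--35.
\bibitem[KeLi99]{KL} G. Keller and C. Liverani, \textit{Stability of the spectrum for transfer operators.} Ann. Scuola Norm. Sup. Pisa 28(1999), 141--152.
\bibitem[Ku90]{Ku} H. Kunita, \textit{Stochastic flows and stochastic differential equations.} Cambridge University Press, 1990.
\bibitem[Li04]{Li} C. Liverani, \textit{On contact Anosov flows.} Ann. of Math. 159(2004), 1275--1312.
\bibitem[Mo26]{Mo} J. Moy, \textit{Spectral gap for Pollicott--Ruelle resonances on random coverings of Anosov surfaces.} arXiv:2602.03726.
\bibitem[NoZw15]{NZ} S. Nonnenmacher and M. Zworski, \textit{Decay of correlations for normally hyperbolic trapping.} Invent. Math. 200(2015), 345--438.
\bibitem[PPS15]{PPS} F. Paulin, M. Pollicott and B. Schapira, \textit{Equilibrium states in negative curvature.} Ast\'erisque 373(2015).
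\bibitem[Pi99]{Pi} S. Yu. Pilyugin, \textit{Shadowing in dynamical systems.} Lecture Notes in Mathematics 1706, Springer, 1999.
\bibitem[ReTa22]{RT} Q. Ren and Z. Tao, \textit{Spectral asymptotics for kinetic Brownian motion on Riemannian manifolds.} arXiv:2212.05394.
\bibitem[SiRi01]{SR} M. Sieber and K. Richter, \textit{Correlations between periodic orbits and their r\^ole in spectral statistics.} Phys. Scripta T90(2001), 128--133.
\bibitem[TaZw23]{TZ} Z. Tao and M. Zworski, \textit{Optimal enhanced dissipation for contact Anosov flows.} arXiv:2311.01000.
\bibitem[Ts10]{Ts} M. Tsujii, \textit{Quasi-compactness of transfer operators for contact Anosov flows.} Nonlinearity 23(2010), 1495--1545.
\end{thebibliography}

\end{document}
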